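\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\vr}{\varrho}
\newcommand{\tvr}{\widetilde{\varrho}}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\tvu}{\widetilde{\mathbf{u}}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\vw}{\mathbf{w}}
\newcommand{\vz}{\mathbf{z}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vf}{\mathbf{f}}
\newcommand{\vg}{\mathbf{g}}
\newcommand{\vF}{\mathbf{F}}
\newcommand{\vU}{\mathbf{U}}
\newcommand{\vV}{\mathbf{V}}
\newcommand{\bfphi}{\boldsymbol{\varphi}}
\newcommand{\Div}{{\rm div}_x\,}
\newcommand{\Grad}{\nabla_x}
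\newcommand{\Del}{\Delta_x}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\intO}[1]{\int_\Omega #1 \dx}
\newcommand{\ep}{\varepsilon}
\newcommand{\aleq}{\lesssim}
\newcommand{\Ov}[1]{\overline{#1}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\DD}{\mathcal{D}}

\begin{document}

\title{\bf Data assimilation and the regularity of all weak solutions\\ to the steady compressible Navier--Stokes system\\ at low Mach number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study steady flows of a viscous isentropic gas in a bounded three--dimensional domain with no--slip walls, driven by an arbitrarily large force. For any adiabatic exponent $\gamma>1$, every finite energy weak solution is shown to be strong and free of vacuum if the Mach number lies below a threshold determined by the size of the force. For generic forces, the weak solutions are in one--to--one correspondence with the steady incompressible flows. The proof nudges a strong solution towards the weak one.
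\end{abstract}

\section{Introduction}\label{i}

Steady solutions of the compressible Navier--Stokes system exist for arbitrarily large forces in the class of weak solutions. This was shown by Lions \cite{Li} for the adiabatic exponent $\gamma>5/3$, by Frehse, Steinhauer and Weigant \cite{FSW} for $\gamma>4/3$, and for all $\gamma>1$ by Jiang and Zhou \cite{JZ} (periodic flows) and Plotnikov and Weigant \cite{PW} (no--slip walls). Whether these solutions are regular, whether they contain vacuum, and how many of them there are, has remained open for large non--potential forces. Lions \cite[Chapter 6]{Li} obtained local bounds on the density for $\gamma>3$, and further regularity \emph{provided} the density stays away from zero. Pokorn\'y and Mucha \cite{PM} constructed solutions with bounded density for $\gamma>3$ and slip walls, while {\L}asica \cite{La} excluded vacuum in two dimensions by making the pressure singular at zero density.

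\medskip
There is a parallel theory of strong solutions, developed for small forces by Valli \cite{Va} and Beir\~ao da Veiga \cite{BdV}. Its extensions to flows with small Mach number or large mass, including large forces, are due to Choe and Jin \cite{CJ}, Dou et al. \cite{DJJY}, and Axmann, Mucha and Pokorn\'y \cite{AMP}. These works produce \emph{some} regular solution and give no information on the others. A weak--strong uniqueness principle cannot close the gap, since for large forces even the incompressible problem may have several solutions.

\medskip
Our way around this obstacle comes from continuous data assimilation in the sense of Azouani, Olson and Titi \cite{AOT}. Feireisl and Neves \cite{FN} recently applied this method to weak solutions of an evolutionary compressible system. Their idea is to pass to a low Mach number limit with regular solutions, to tune the nudging parameters on the limit problem, and to return to the compressible system by means of the relative energy. We use this idea as a regularity method. Nudged solutions have served to detect regularity of incompressible flows in Biswas and Price \cite{BP} and Balakrishna and Biswas \cite{BB}, and to compute steady incompressible flows in Li et al. \cite{LHRV}. See also Feireisl \cite{Fe} for data assimilation in the barotropic system with a regular observed solution.

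\subsection{Problem formulation}

Let $\Omega\subset R^3$ be a bounded domain of class $C^2$. The density $\vr=\vr(x)$ and the velocity $\vu=\vu(x)$ of a steady flow satisfy
\begin{align}
\Div(\vr\vu)&=0,\label{i1}\\
\Div(\vr\vu\otimes\vu)+\frac1{\ep^2}\Grad p(\vr)&=\Div\mathbb S(\Grad\vu)+\vr\vf,\label{i2}\\
\vu|_{\partial\Omega}=0,\qquad \langle\vr\rangle&=1.\label{i3}
\end{align}
Here $\langle\cdot\rangle$ is the mean value over $\Omega$, $\ep\in(0,1]$ is the Mach number, and $\vf\in L^\infty(\Omega;R^3)$ is a given force. Borrowing the terminology of \cite{FN}, we call \eqref{i1}--\eqref{i3} the \emph{observed system}. Its formal limit for $\ep\to0$ is the \emph{target system}
\begin{equation}\label{i4}
\Div\vv=0,\qquad \vv\cdot\Grad\vv+\Grad\Pi=\mu\Del\vv+\vf,\qquad \vv|_{\partial\Omega}=0,\qquad\langle\Pi\rangle=0.
\end{equation}
All weak solutions of \eqref{i4} are regular, whatever the size of $\vf$.

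\subsection{Data assimilation as a regularity method}

With a weak solution $(\vr,\vu)$ we associate the \emph{synchronized system}
\begin{equation}\label{i5}
\begin{aligned}
\Div(\tvr\tvu)&=0,\qquad \tvu|_{\partial\Omega}=0,\qquad\langle\tvr\rangle=1,\\
\Div(\tvr\tvu\otimes\tvu)+\frac1{\ep^2}\Grad p(\tvr)&=\Div\mathbb S(\Grad\tvu)+\tvr\vf-\Lambda I_\delta[\tvu-\vu],
\end{aligned}
\end{equation}
where $\Lambda\ge0$ and $I_\delta$ is an interpolant of finite rank. The weak solution enters \eqref{i5} only through the bounded function $I_\delta[\vu]$, so \eqref{i5} can be solved in a class of regular functions. In \cite{FN} the synchronized solution approximates the observed one up to a small error. Here the two turn out to be \emph{equal} for each sufficiently small $\ep>0$, and the observed solution inherits the regularity of the synchronized one.

The outcome is Theorem \ref{T1} below. As far as we know, it is the first result on the regularity of all steady weak solutions, and on the absence of vacuum, for three--dimensional flows driven by general large forces. The proof has three steps.

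\begin{itemize}
\item We derive bounds for all weak solutions, uniformly in $\ep$, and show that these solutions accumulate at solutions of the target system.
\item We choose $\Lambda$ and $\delta$ so that the nudged linearization of the target system is invertible. This yields a strong solution of \eqref{i5}.
\item We identify the observed and the synchronized solution by the relative energy inequality, combined with an estimate of the pressure difference.
\end{itemize}

Section \ref{m} contains the hypotheses and the statements of the results. The three steps are carried out in Sections \ref{a}, \ref{s} and \ref{r}, respectively.

\section{Preliminaries, main results}\label{m}

We write $\|\cdot\|_q$ and $\|\cdot\|_{k,q}$ for the norms in $L^q(\Omega)$ and $W^{k,q}(\Omega)$, and $q'$ for the conjugate exponent. The notation $a\aleq b$ means $a\le Cb$, with $C$ independent of $\ep$.

\subsection{Constitutive relations and interpolants}

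We suppose
\begin{equation}\label{m1}
p(\vr)=\frac{\vr^\gamma}{\gamma},\quad\gamma>1,\qquad
\mathbb S(\Grad\vu)=\mu\Big(\Grad\vu+\Grad^t\vu-\frac23\Div\vu\,\mathbb I\Big)+\eta\,\Div\vu\,\mathbb I,\quad\mu>0,\ \eta\ge0.
\end{equation}
With $\lambda=\eta+\mu/3$ and $\nu=\mu+\lambda$, we put
\[
\LL\vu=\Div\mathbb S(\Grad\vu)=\mu\Del\vu+\lambda\Grad\Div\vu,\qquad
\DD(\vu,\bfphi)=\intO{\big(\mu\Grad\vu:\Grad\bfphi+\lambda\,\Div\vu\,\Div\bfphi\big)}.
\]
The interpolant $I_\delta$ is an $L^2$--orthogonal projection onto a finite--dimensional subspace of $L^\infty(\Omega;R^3)$ such that
\begin{equation}\label{m2}
\|\vw-I_\delta[\vw]\|_2\le\delta\|\Grad\vw\|_2\quad\mbox{for all }\vw\in W^{1,2}_0(\Omega;R^3).
\end{equation}
For example, one may project onto sufficiently many eigenfunctions of the Dirichlet Laplacian.

\subsection{Weak solutions to the observed system}

\begin{Definition}[\bf Weak solution]\label{D1}
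A pair $(\vr,\vu)$ is a \emph{weak solution} of \eqref{i1}--\eqref{i3} if it has the following properties.
\begin{itemize}
\item $\vr\in L^\gamma(\Omega)$, $\vr\ge0$, $\langle\vr\rangle=1$, $\vu\in W^{1,2}_0(\Omega;R^3)$, and $\vr|\vu|^2\in L^1(\Omega)$.
\item For all $\psi\in C^1(\Ov\Omega)$,
\begin{equation}\label{m3}
\intO{\vr\vu\cdot\Grad\psi}=0.
\end{equation}
\item For all $\bfphi\in C_c^\infty(\Omega;R^3)$,
\begin{equation}\label{m4}
\intO{\Big[\vr\vu\otimes\vu:\Grad\bfphi+\frac1{\ep^2}p(\vr)\Div\bfphi\Big]}=\DD(\vu,\bfphi)-\intO{\vr\vf\cdot\bfphi}.
\end{equation}
\item The energy inequality holds:
\begin{equation}\label{m5}
\DD(\vu,\vu)\le\intO{\vr\vf\cdot\vu}.
\end{equation}
\end{itemize}
\end{Definition}

This is the usual class of bounded energy weak solutions, cf. \cite{NS}, except that we do not require the renormalized equation of continuity. By cut--off, mollification and dominated convergence, \eqref{m4} extends to all Lipschitz functions $\bfphi$ vanishing on $\partial\Omega$.

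\subsection{Auxiliary results}

We use three classical facts. For the first two see Galdi \cite[Chapters III, IV, IX]{Ga}.

\medskip\noindent
{\bf Bogovskii operator.} There is a linear operator $\mathcal B$, defined on functions with zero mean, such that $\Div\mathcal B[z]=z$ and $\|\mathcal B[z]\|_{W^{1,t}_0}\aleq\|z\|_t$ for all $1<t<\infty$. Moreover, if $Q\in L^1(\Omega)$ and $\Grad Q\in W^{-1,t}$, then
\begin{equation}\label{m6}
\|Q-\langle Q\rangle\|_t\aleq\|\Grad Q\|_{-1,t}.
\end{equation}

\noindent
{\bf Stokes problem.} If $\langle G\rangle=0$, the problem $-\mu\Del\vU+\Grad Q=\vF$, $\Div\vU=G$, $\vU|_{\partial\Omega}=0$, $\langle Q\rangle=0$ is uniquely solvable, with
\begin{equation}\label{m7}
\|\Grad\vU\|_2\aleq\|\vF\|_{-1,2}+\|G\|_2,\qquad
\|\vU\|_{2,q}+\|Q\|_{1,q}\aleq\|\vF\|_q+\|G\|_{1,q},\quad 1<q<\infty.
\end{equation}
For $\vf\in L^\infty$, the weak solutions $(\vv,\Pi)$ of \eqref{i4} form a non--empty bounded subset of $W^{2,q}\times W^{1,q}$ for every finite $q$.

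\medskip\noindent
{\bf Trace inequality} (Adams \cite{Ad}). Let $t>2$, and let $\sigma\ge0$ be a function on $\Omega$ such that $\int_{B_R\cap\Omega}\sigma\dx\le MR^{t/2}$ for all balls $B_R\subset R^3$ of radius $R$. Then
\begin{equation}\label{m8}
\intO{\sigma|\vw|^t}\le C(t)\,M\,\|\Grad\vw\|_2^t\quad\mbox{for all }\vw\in W^{1,2}_0(\Omega;R^3).
\end{equation}

\subsection{Main results}

\begin{Theorem}[\bf Regularity of all weak solutions]\label{T1}
Let $\Omega\subset R^3$ be a bounded domain of class $C^2$, and let \eqref{m1} hold. Let $\Ov f>0$ and $3<q<\infty$ be given.

Then there exist $\ep_0>0$ and $C>0$, depending only on $\Omega,\gamma,\mu,\eta,\Ov f,q$, such that every weak solution $(\vr,\vu)$ of \eqref{i1}--\eqref{i3} with
\[
0<\ep<\ep_0,\qquad\|\vf\|_\infty\le\Ov f
\]
belongs to $W^{1,q}(\Omega)\times W^{2,q}(\Omega;R^3)$ and satisfies
\begin{equation}\label{m9}
\frac12\le\vr\le\frac32\ \mbox{ in }\Ov\Omega,\qquad
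\Big\|\frac{\vr-1}{\ep^2}\Big\|_{1,q}+\|\vu\|_{2,q}\le C.
\end{equation}
Moreover, if $\vf$ is fixed and $\ep_n\to0$, any sequence of weak solutions has a subsequence for which
\begin{equation}\label{m10}
\frac{\vr_n-1}{\ep_n^2}\to\Pi\ \mbox{ in }C(\Ov\Omega),\qquad\vu_n\to\vv\ \mbox{ in }C^1(\Ov\Omega;R^3),
\end{equation}
where $(\vv,\Pi)$ solves \eqref{i4}.
\end{Theorem}

A solution $\vv$ of \eqref{i4} is \emph{non--degenerate} if the problem
\[
-\mu\Del\vz+\vv\cdot\Grad\vz+\vz\cdot\Grad\vv+\Grad Q=0,\qquad\Div\vz=0,\qquad\vz\in W^{1,2}_0(\Omega;R^3),
\]
admits only $\vz=0$. Theorem \ref{T1} makes no assumption of this kind. If we add one, the weak solutions can be counted.

\begin{Theorem}[\bf Number of weak solutions]\label{T2}
Let $\Omega$, $p$, $\mathbb S$ be as in Theorem \ref{T1}. Let $\vf\in L^\infty(\Omega;R^3)$ be such that all solutions of \eqref{i4} are non--degenerate.

Then \eqref{i4} has a finite number $k$ of solutions, and there is $\ep_1>0$ such that \eqref{i1}--\eqref{i3} has exactly $k$ weak solutions for every $0<\ep<\ep_1$.
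\end{Theorem}

By the theorem of Foias and Temam \cite{FT}, the hypothesis of Theorem \ref{T2} holds whenever the solenoidal part of $\vf$ lies in a certain open dense subset of the space of solenoidal $L^2$ fields. It also holds, with $k=1$, if $\|\vf\|_2\le c(\Omega)\mu^2$.

\begin{Remark}\label{R1}
The restriction on the Mach number cannot be removed. If $\vf=\Grad F$ with $F\in C^1(\Ov\Omega)$, there is the well known hydrostatic solution
\[
\vu=0,\qquad\vr=\big[(\gamma-1)\ep^2(F-c)_+\big]^{\frac1{\gamma-1}},
\]
with $c$ determined by $\langle\vr\rangle=1$, cf. \cite{BdV}. It vanishes on an open set once $\ep^2\langle(F-\min F)^{1/(\gamma-1)}\rangle^{\gamma-1}>1/(\gamma-1)$. Thus $\ep_0\aleq\Ov f^{\,-1/2}$ necessarily. Our proof uses compactness and gives no explicit lower bound on $\ep_0$.
\end{Remark}

\section{Asymptotic limit of the observed system as $\ep\to0$}\label{a}

In this section, $(\vr,\vu)$ is any weak solution with $0<\ep\le1$ and $\|\vf\|_\infty\le\Ov f$. The constants do not depend on the solution. Singular test functions of the type used below, and the idea of estimating a higher moment of the velocity, come from the existence theory \cite{FSW,JZ,PW}. We need the estimates for arbitrary weak solutions and uniformly in $\ep$, so we give complete proofs.

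\subsection{Weighted estimates of the momentum flux}

Put
\[
\vU=\ep\vu,\qquad\TT=p(\vr)\mathbb I+\vr\vU\otimes\vU,\qquad e={\rm trace}\,\TT,\qquad N=1+\intO{e}<\infty.
\]
The matrix $\TT$ is symmetric and positive semi--definite. Inequality \eqref{m5} gives $\|\Grad\vU\|_2^2\aleq\intO{\vr|\vU|}\aleq N^{1/2}$. Multiplying \eqref{m4} by $\ep^2$, we therefore get
\begin{equation}\label{a1}
\|\Grad\vU\|_2\aleq N^{1/4},\qquad
\Big|\intO{\TT:\Grad\bfphi}\Big|\aleq N^{1/4}\|\Grad\bfphi\|_2+\|\bfphi\|_\infty
\end{equation}
for all Lipschitz $\bfphi$ vanishing on $\partial\Omega$.

Fix a small $d_*>0$ and a function $d\in C^2(\Ov\Omega)$, $|\Grad d|\le1$, such that $d={\rm dist}(\cdot,\partial\Omega)$ where this distance is at most $4d_*$, and $d\ge4d_*$ elsewhere. Denote
\[
T_d=\Grad d\cdot\TT\Grad d,\qquad\Omega_\ell=\{x\in\Omega\mid\ell<d(x)\le2\ell\},\quad0<\ell\le\max d.
\]
We have $T_d\ge p(\vr)$ on $\{d<4d_*\}$, and $|\TT\Grad d|\le(T_d\,e)^{1/2}$ everywhere. Normal coordinates at the boundary show that
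\begin{equation}\label{a2}
\big|\{x\in\Omega\mid|d(x)-d(x_0)|+|x-x_0|^2<t\}\big|\aleq t^2\quad\mbox{if }d(x_0)\le2d_*,\ t>0.
\end{equation}

\begin{Lemma}\label{L1}
Let $0<\alpha<1$. Then, with constants depending on $\alpha$,
\begin{align}
\int_{\Omega_\ell}p(\vr)\dx&\aleq\ell N+\ell^{1/2}N^{1/4},\label{a3}\\
\int_{\{d>\ell\}}\frac{e}{|x-x_0|^\alpha}\dx&\aleq\ell^{\frac\alpha2-1}N\quad\mbox{for all }x_0\in\Omega_\ell,\label{a4}\\
\int_{B_R\cap\Omega}p(\vr)\dx&\aleq R^\alpha N\quad\mbox{for all balls }B_R.\label{a5}
\end{align}
\end{Lemma}

\begin{proof}
{\bf Step 1.} Estimate \eqref{a3} is trivial for $\ell>d_*$. Otherwise take $\bfphi=\min\{d,3\ell\}\Grad d$ in \eqref{a1}. Then $\TT:\Grad\bfphi\ge1_{\{d<3\ell\}}T_d-C\ell e$, $\|\Grad\bfphi\|_2\aleq\ell^{1/2}$ and $\|\bfphi\|_\infty\aleq\ell$. This gives \eqref{a3}.

\medskip\noindent
{\bf Step 2.} Let $x_0\in\Omega$, $d_0=d(x_0)\le2d_*$. We claim that
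\begin{equation}\label{a6}
\intO{\frac{T_d}{\big(|d-d_0|+|x-x_0|^2\big)^\alpha}}\aleq N.
\end{equation}
For $0<h<1$, set
\[
G(t,x)=\frac{t}{(h+|t|+|x-x_0|^2)^\alpha},\qquad\Psi(x)=G(d(x)-d_0,x)+G(d(x)+d_0,x),
\]
and $Z=h+|d-d_0|+|x-x_0|^2$. The function $\Psi$ is Lipschitz and bounded uniformly in $h$. It vanishes on $\partial\Omega$ because $G$ is odd in $t$. Since $d+d_0\ge|d-d_0|$, we have
\[
\Grad\Psi=A\,\Grad d+B\,(x-x_0),\qquad(1-\alpha)Z^{-\alpha}\le A\le2Z^{-\alpha},\qquad|B|\le4Z^{-\alpha}.
\]
For $\bfphi=\Psi\Grad d$, Young's inequality and the bound $|x-x_0|^2Z^{-\alpha}\aleq1$ yield
\[
\TT:\Grad\bfphi\ge(1-\alpha)Z^{-\alpha}T_d-4Z^{-\alpha}|x-x_0|(T_d\,e)^{1/2}-Ce\ge\frac{1-\alpha}2Z^{-\alpha}T_d-Ce.
\]
By \eqref{a2} and $\alpha<1$, we have $\|\Grad\bfphi\|_2^2\aleq1+\intO{Z^{-2\alpha}}\aleq1$. Now \eqref{a6} follows from \eqref{a1} as $h\to0$.

\medskip\noindent
{\bf Step 3.} Let $x_0\in\Omega_\ell$. Take smooth functions $0\le\chi_1,\chi_2\le1$ with $\chi_1=0$ on $[0,\frac12]$, $\chi_1=1$ on $[1,\infty)$, $\chi_2=1$ on $[0,1]$, $\chi_2=0$ on $[2,\infty)$. Put
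\[
\bfphi=\chi\,\frac{x-x_0}{(h+|x-x_0|)^\alpha},\qquad\chi=\chi_1\Big(\frac d\ell\Big)\chi_2\Big(\frac{|x-x_0|^2}\ell\Big),\qquad S=\{d\le\ell,\ |x-x_0|^2\le2\ell\}.
\]
The radial field in $\bfphi$ is bounded. Its gradient is symmetric, with eigenvalues between $(1-\alpha)(h+|x-x_0|)^{-\alpha}$ and $(h+|x-x_0|)^{-\alpha}$. Hence
\[
\TT:\Grad\bfphi\ge\frac{(1-\alpha)\chi e}{(h+|x-x_0|)^\alpha}-\frac C\ell\,1_S\,(T_d\,e)^{1/2}-\frac C{\ell^{1/2}}\,e.
\]
We have $|S|\aleq\ell^2$ and $\int_ST_d\dx\aleq\ell^\alpha N$. This follows from \eqref{a2} and \eqref{a6} if $\ell\le d_*$, and is trivial otherwise. In particular, $\|\Grad\bfphi\|_2\aleq1$. Thus \eqref{a1} and the Cauchy--Schwarz inequality give, as $h\to0$,
\[
\intO{\frac{\chi e}{|x-x_0|^\alpha}}\aleq\big(\ell^{\frac\alpha2-1}+\ell^{-\frac12}+1\big)N\aleq\ell^{\frac\alpha2-1}N.
\]
The set $\{|x-x_0|^2>\ell\}$ contributes at most $\ell^{-\alpha/2}N\aleq\ell^{\alpha/2-1}N$ to the integral in \eqref{a4}. This proves \eqref{a4}.

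\medskip\noindent
{\bf Step 4.} It is enough to check \eqref{a5} for $R\le d_*$ and balls centered at $x_0\in\Omega$. If $d(x_0)\le2d_*$, use \eqref{a6}. If $d(x_0)>2d_*$, use \eqref{a4} with $\ell=d(x_0)/2$.
\end{proof}

\subsection{Uniform bounds}

\begin{Lemma}\label{L2}
We have $N\aleq1$.
\end{Lemma}

\begin{proof}
Let $0<\theta<\frac12$ and $\alpha=\frac{1-2\theta}{1-\theta}$. A ball that meets $\Omega_\ell$ is contained in a ball of twice the radius centered in $\Omega_\ell$. Therefore \eqref{a4} and H\"older's inequality imply
\[
\int_{B_R\cap\Omega_\ell}e^{1-\theta}\dx\aleq\big(\ell^{\frac\alpha2-1}NR^\alpha\big)^{1-\theta}R^{3\theta}=\ell^{-\frac12}N^{1-\theta}R^{1+\theta}.
\]
Using \eqref{m8} with $t=2+2\theta$, together with \eqref{a1}, we obtain
\begin{equation}\label{a7}
\int_{\Omega_\ell}\vr^{1-\theta}|\vU|^4\dx\le\int_{\Omega_\ell}e^{1-\theta}|\vU|^{2+2\theta}\dx\aleq\ell^{-\frac12}N^{1-\theta+\frac{1+\theta}2}\le\ell^{-\frac12}N^{\frac32}.
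\end{equation}

Next we estimate the mass contained in $\Omega_\ell$. As $|\Omega_\ell|\aleq\ell$ and $\langle\vr\rangle=1$, H\"older's inequality and \eqref{a3} yield
\[
\int_{\Omega_\ell}\vr\dx\aleq\min\big\{1,\ell N^{\frac1\gamma}\big\}+\ell^{1-\frac1{2\gamma}}N^{\frac14}\aleq\ell^{\frac12+\kappa}N^{\frac12-\kappa},\qquad\kappa=\frac{\gamma-1}{4(\gamma+1)},
\]
where we have used $\min\{1,a\}\le a^{\frac12+\kappa}$. We interpolate this bound with $\intO{\vr^\gamma}\aleq N$. If $\theta>0$ and $s_1\in(1,\frac32)$ are fixed close enough to $0$ and $1$, depending only on $\gamma$, we get
\begin{equation}\label{a8}
\|\vr^{1+\theta}\|_{L^{s_1/(2-s_1)}(\Omega_\ell)}\aleq\ell^{\frac12+\frac\kappa2}N^{\frac12-\frac\kappa2}.
\end{equation}
Write $\vr|\vU|^2=(\vr^{1-\theta}|\vU|^4)^{1/2}(\vr^{1+\theta})^{1/2}$. Then \eqref{a7} and \eqref{a8} give $\|\vr|\vU|^2\|_{L^{s_1}(\Omega_\ell)}\aleq\ell^{\kappa/4}N^{1-\kappa/4}$. Summation over $\ell=2^{-j}\max d$, $j\ge1$, leads to
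\[
\big\|\vr|\vU|^2\big\|_{s_1}\aleq N^{1-\frac\kappa4}.
\]
Since $L^1\hookrightarrow W^{-1,s_1}$, the momentum equation and \eqref{m6} imply $\|p(\vr)-\langle p(\vr)\rangle\|_{s_1}\aleq N^{1-\kappa/4}$. Finally, $\vr\le2$ on a set of measure at least $|\Omega|/2$, so that $\langle p(\vr)\rangle\aleq1+\|p(\vr)-\langle p(\vr)\rangle\|_1$. Altogether, $N\aleq N^{1-\kappa/4}$.
\end{proof}

\begin{Proposition}[\bf Uniform bounds]\label{P1}
There are $\tau>0$ and $1<s<\min\{\gamma,\frac32\}$, depending only on $\gamma$, such that $\frac1s+\frac\tau\gamma\ge1$ and
\begin{equation}\label{a9}
\big\|\sigma|\vw|^2\big\|_s\aleq\|\sigma\|_\gamma^\tau\|\Grad\vw\|_2^2\quad\mbox{whenever }0\le\sigma\le\vr,\ \vw\in W^{1,2}_0(\Omega;R^3).
\end{equation}
Moreover,
\begin{equation}\label{a10}
\|\Grad\vu\|_2+\big\|\vr|\vu|^2\big\|_s+\|p(\vr)\|_s\aleq1,\qquad\|\vr-1\|_\gamma\aleq\ep^{2/\gamma}.
\end{equation}
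\end{Proposition}

\begin{proof}
As $1+2/\gamma<3$, we can choose $\beta\in(0,1)$ and $s_0\in(1,\gamma)$ with $s_0+(3-\beta)s_0/\gamma\le3$. Fix $\alpha\in(\beta,1)$ and set $\tau=1-\beta/\alpha$. By \eqref{a5} and Lemma \ref{L2}, $\int_{B_R\cap\Omega}\sigma^\gamma\dx\aleq R^\beta\|\sigma\|_\gamma^{\gamma\tau}$. For $R\le1$, H\"older's inequality gives
\[
\int_{B_R\cap\Omega}\sigma^{s_0}\dx\aleq\|\sigma\|_\gamma^{\tau s_0}R^{3-(3-\beta)s_0/\gamma}\le\|\sigma\|_\gamma^{\tau s_0}R^{s_0}.
\]
The resulting bound also holds for $R>1$, since $\|\sigma\|_\gamma\aleq1$. Thus \eqref{m8} with $t=2s_0$ proves \eqref{a9} for every $s\le s_0$. We fix $s>1$ close enough to $1$ to meet the remaining requirements.

By \eqref{m5} and \eqref{a9}, $\|\Grad\vu\|_2^2\aleq\|\vr|\vu|^2\|_1^{1/2}\aleq\|\Grad\vu\|_2$. Hence $\|\Grad\vu\|_2+\|\vr|\vu|^2\|_s\aleq1$. Now \eqref{m4} and \eqref{m6} give $\|p(\vr)-p(c)\|_s\aleq\ep^2$, where $p(c)=\langle p(\vr)\rangle\aleq1$. Since $|\vr-c|^\gamma\le|\vr^\gamma-c^\gamma|$, we get $\|\vr-c\|_\gamma\aleq\ep^{2/\gamma}$. The condition $\langle\vr\rangle=1$ then shows $|c-1|\aleq\ep^{2/\gamma}$.
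\end{proof}

\subsection{Convergence to the target system}

Let $(\vr_n,\vu_n)$ be weak solutions corresponding to $\ep_n\to0$ and $\|\vf_n\|_\infty\le\Ov f$. Along a subsequence,
\begin{equation}\label{a11}
\vf_n\to\vf\ \mbox{ weakly-* in }L^\infty,\qquad\vu_n\to\vv\ \mbox{ weakly in }W^{1,2}_0\mbox{ and strongly in }L^2.
\end{equation}
By Proposition \ref{P1},
\[
\intO{|\vr_n-1||\vu_n|^2}\aleq\big\|\min\{\vr_n,2\}-1\big\|_{3/2}\|\vu_n\|_6^2+\|(\vr_n-2)_+\|_\gamma^\tau\|\Grad\vu_n\|_2^2\to0.
\]
Consequently, $\vr_n\vu_n\to\vv$ and $\vr_n\vu_n\otimes\vu_n\to\vv\otimes\vv$ in $L^1$. Passing to the limit in \eqref{m3}, and in \eqref{m4} with solenoidal $\bfphi$, we see that $\vv$ solves the target system \eqref{i4}. In particular, $\vv\in W^{2,q}$ for all finite $q$.

\section{Strong solutions to the synchronized system}\label{s}

Throughout this section, $3<q<\infty$ and a solution $(\vv,\Pi)$ of \eqref{i4} are fixed. The constants may depend on $\vv$, $\Lambda$ and $I_\delta$.

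\subsection{Nudging the target system}

Denote
\[
\KK\vz=\vv\cdot\Grad\vz+\vz\cdot\Grad\vv+\Lambda I_\delta[\vz].
\]
We call the pair $(\Lambda,\delta)$ \emph{admissible} if the only solenoidal $\vz\in W^{1,2}_0$ satisfying $-\mu\Del\vz+\KK\vz+\Grad Q=0$ for some $Q$ is $\vz=0$. Thus $\Lambda=0$ is admissible exactly when $\vv$ is non--degenerate. For any $\vv$, the choice
\begin{equation}\label{s1}
M=1+\|\Grad\vv\|_\infty,\qquad\Lambda=2M,\qquad\delta^2=\frac\mu{8M}
\end{equation}
is admissible. Indeed, \eqref{m2} and the orthogonality of $I_\delta$ imply
\begin{equation}\label{s2}
2M\|\vz\|_2^2\le\Lambda\|I_\delta[\vz]\|_2^2+\frac\mu4\|\Grad\vz\|_2^2\quad\mbox{for all }\vz\in W^{1,2}_0,
\end{equation}
whereas a solution of the homogeneous problem satisfies $\mu\|\Grad\vz\|_2^2+\Lambda\|I_\delta[\vz]\|_2^2\le M\|\vz\|_2^2$.

For any admissible pair,
\begin{equation}\label{s3}
\|\Grad\vz\|_2\aleq\|-\LL\vz+\KK\vz+\Grad Q\|_{-1,2}+\|\Div\vz\|_2\quad\mbox{for all }\vz\in W^{1,2}_0,\ Q\in L^2.
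\end{equation}
To see this, note that $\|\KK\vz\|_{-1,2}\aleq\|\vz\|_2$. Hence \eqref{m7} gives \eqref{s3} with the additional term $\|\vz\|_2$ on the right. This term is removed by the usual contradiction argument, using the compact embedding $W^{1,2}_0\hookrightarrow L^2$ and admissibility.

\subsection{A linear compressible problem}

The next lemma is a variant of the linear theory of Beir\~ao da Veiga \cite{BdV}. The proof works with the effective viscous flux, as in Novotn\'y and Padula \cite{NP}.

\begin{Lemma}\label{L3}
Let $(\Lambda,\delta)$ be admissible. There are $a_0,C_1>0$ with the following property. If $\va\in W^{2,q}\cap W^{1,q}_0$, $\|\va\|_{2,q}\le a_0$, and $\vF\in L^q$, then the problem
\begin{equation}\label{s4}
-\LL\vU+\KK\vU+\Grad\pi=\vF,\qquad\Div\vU+\Div(\pi\va)=0,\qquad\vU|_{\partial\Omega}=0,\qquad\langle\pi\rangle=0
\end{equation}
has a unique solution in $W^{2,q}\times W^{1,q}$, and $\|\vU\|_{2,q}+\|\pi\|_{1,q}\le C_1\|\vF\|_q$.
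\end{Lemma}

\begin{proof}
{\bf Step 1: Transport equation.} Let $X_t$ be the flow of $\nu\va$. It consists of $C^1$ diffeomorphisms of $\Omega$. For $Y\in W^{1,q}$, the function
\[
\mathcal R[Y]=\int_0^\infty\exp\Big(-t-\nu\int_0^t(\Div\va)\circ X_{-t'}\,{\rm d}t'\Big)\,Y\circ X_{-t}\ {\rm d}t
\]
solves $\pi+\nu\Div(\pi\va)=Y$. We have $|\Grad X_{\pm t}|\aleq\exp(Ca_0t)$ and $W^{1,q}\hookrightarrow L^\infty$. Thus the $W^{1,q}$ norm of the integrand is bounded by $C(1+t)\exp(-t+Ca_0t)\|Y\|_{1,q}$. For small $a_0$, it follows that $\mathcal R$ is bounded on $W^{1,q}$ uniformly in $\va$. Multiplying the equation by $\pi$, we see that its solution is unique in $W^{1,q}$.

Suppose that $h\in W^{1,q}$ is harmonic. Interior estimates give $\|{\rm dist}(\cdot,\partial\Omega)\Grad^2h\|_q\aleq\|\Grad h\|_q$, and $|\va|\aleq a_0\,{\rm dist}(\cdot,\partial\Omega)$. Hence $\|\Div(h\va)\|_{1,q}\aleq a_0\|h\|_{1,q}$. By uniqueness, $\mathcal R[h]-h=-\nu\mathcal R[\Div(h\va)]$, and so
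\begin{equation}\label{s5}
\|\mathcal R[h]-h\|_{1,q}\aleq a_0\|h\|_{1,q}.
\end{equation}

\noindent
{\bf Step 2: Problem \eqref{s4} without $\KK$.} Let $Y_0\in W^{1,q}_0$ solve $\Del Y_0=\Div\vF$, so that $\|Y_0\|_{1,q}\aleq\|\vF\|_q$. Given a harmonic $h\in W^{1,q}$, put
\[
Y=Y_0+h,\qquad\pi=\mathcal R[Y],\qquad G=\frac{\pi-Y}\nu=-\Div(\pi\va).
\]
Then $G\in W^{1,q}$ and $\langle G\rangle=0$. Let $(\vU,Q)$ solve the Stokes problem with data $(\vF,G)$. As $\Del(Q-\mu G)=\Div\vF$, the function $h'=Q-\mu G-Y_0$ is harmonic. By \eqref{m7} and \eqref{s5}, the affine map $h\mapsto h'$ is a contraction in $W^{1,q}$ for small $a_0$. Its fixed point satisfies $\|h\|_{1,q}\aleq\|\vF\|_q$. At the fixed point, $\pi=Y+\nu G=Q+\lambda G$. Therefore $-\LL\vU+\Grad\pi=\vF$, $\langle\pi\rangle=0$, and $\|\vU\|_{2,q}+\|\pi\|_{1,q}\aleq\|\vF\|_q$.

This solution is unique. Indeed, for $\vF=0$, we get $\|\pi\|_2\aleq\|\Grad\vU\|_2$ from \eqref{m6}, while
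\[
\DD(\vU,\vU)=-\frac12\intO{\pi^2\,\Div\va}\aleq a_0\|\Grad\vU\|_2^2.
\]

\noindent
{\bf Step 3: The full problem.} Let $(\vU,\pi)$ solve \eqref{s4}. We apply Step 2 with the right--hand side $\vF-\KK\vU$, interpolate $W^{1,q}$ between $W^{1,2}$ and $W^{2,q}$, and use \eqref{s3}:
\[
\|\vU\|_{2,q}+\|\pi\|_{1,q}\aleq\|\vF\|_q+\|\Grad\vU\|_2\aleq\|\vF\|_q+a_0\|\pi\|_{1,q}.
\]
For small $a_0$, this gives the required estimate and uniqueness. Since $\KK:W^{2,q}\to L^q$ is compact, existence follows from the Fredholm alternative.
\end{proof}

\subsection{Existence for the synchronized system}

\begin{Proposition}[\bf Synchronized solutions]\label{P2}
Let $(\Lambda,\delta)$ be admissible. Suppose $\ep_n\to0$, $\vf_n\to\vf$ weakly-* in $L^\infty$, and $\vu_n\to\vv$ in $L^2$. Then, for all large $n$, system \eqref{i5} with the data $(\ep_n,\vf_n,\vu_n)$ has a solution $(\tvr_n,\tvu_n)$ such that
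\begin{equation}\label{s6}
\tvr_n=1+\ep_n^2\pi_n,\qquad\sup_n\big(\|\pi_n\|_{1,q}+\|\tvu_n\|_{2,q}\big)<\infty.
\end{equation}
In addition, $\pi_n\to\Pi$ in $C(\Ov\Omega)$ and $\tvu_n\to\vv$ in $C^1(\Ov\Omega;R^3)$.
\end{Proposition}

\begin{proof}
With $\tvr=1+\ep_n^2\pi$ and $\tvu=\vU$, system \eqref{i5} takes the form \eqref{s4}, where $\va=\ep_n^2\vU$ and $\vF=\vF_n(\vU,\pi)$,
\begin{align*}
\vF_n(\vV,\sigma)&=\vf_n+\vv\cdot\Grad\vv+\Lambda I_\delta[\vu_n]-(\vV-\vv)\cdot\Grad(\vV-\vv)+\mathbf E_n(\vV,\sigma),\\
\mathbf E_n(\vV,\sigma)&=\ep_n^2\sigma(\vf_n-\vV\cdot\Grad\vV)-\big(p'(1+\ep_n^2\sigma)-1\big)\Grad\sigma.
\end{align*}
Set
\[
B=\|\vv\|_{2,q}+C_1\Big(2+\sup_n\big\|\vf_n+\vv\cdot\Grad\vv+\Lambda I_\delta[\vu_n]\big\|_q\Big).
\]
For $\omega>0$, consider
\[
\mathcal C=\Big\{(\vV,\sigma)\ \Big|\ \vV|_{\partial\Omega}=0,\ \langle\sigma\rangle=0,\ \|\vV\|_{2,q}+\|\sigma\|_{1,q}\le B,\ \|\Grad(\vV-\vv)\|_2\le\omega\Big\}.
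\]
This is a non--empty, convex and compact subset of $C^1(\Ov\Omega;R^3)\times C(\Ov\Omega)$. By interpolation, $\|(\vV-\vv)\cdot\Grad(\vV-\vv)\|_q\le1$ on $\mathcal C$ if $\omega$ is small. Also, $\|\mathbf E_n\|_q\aleq\ep_n^2$ on $\mathcal C$.

For large $n$ and $(\vV,\sigma)\in\mathcal C$, let $(\vU,\pi)$ be the solution of \eqref{s4} with $\va=\ep_n^2\vV$ and $\vF=\vF_n(\vV,\sigma)$. By Lemma \ref{L3}, $\|\vU\|_{2,q}+\|\pi\|_{1,q}\le B$. Subtracting the target system, we find that $\vz=\vU-\vv$ satisfies
\begin{equation}\label{s7}
-\LL\vz+\KK\vz+\Grad(\pi-\Pi)=\vf_n-\vf+\Lambda I_\delta[\vu_n-\vv]-(\vV-\vv)\cdot\Grad(\vV-\vv)+\mathbf E_n,
\end{equation}
and $\|\Div\vz\|_2\aleq\ep_n^2$. As $\vf_n\to\vf$ strongly in $W^{-1,2}$, estimate \eqref{s3} yields
\begin{equation}\label{s8}
\|\Grad(\vU-\vv)\|_2\le C_2\|\Grad(\vV-\vv)\|_2^2+o(1)\quad\mbox{as }n\to\infty,
\end{equation}
uniformly on $\mathcal C$, with $C_2$ independent of $\omega$. We fix $\omega$ so that also $C_2\omega\le\frac12$. Then $(\vV,\sigma)\mapsto(\vU,\pi)$ maps $\mathcal C$ into itself for large $n$.

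This map is continuous. Indeed, a sequence converging in $\mathcal C$ converges weakly in $W^{2,q}\times W^{1,q}$, which suffices to pass to the limit in \eqref{s4}, and the limit problem has a unique solution. Schauder's theorem provides a fixed point $(\tvu_n,\pi_n)$. By \eqref{s8}, $\tvu_n\to\vv$ in $W^{1,2}$, and therefore in $C^1$. By \eqref{s7} and \eqref{m6}, $\pi_n\to\Pi$ in $L^2$, and therefore uniformly.
\end{proof}

\section{Identification of the observed and synchronized solutions}\label{r}

Let $s$ and $\tau$ be the exponents from Proposition \ref{P1}, and let $q\ge s'$; recall that $s'>3$. We write
\[
p(\vr|\tvr)=p(\vr)-p'(\tvr)(\vr-\tvr)-p(\tvr)\ge0.
\]

\begin{Proposition}[\bf Tracking estimate]\label{P3}
Let $(\vr_n,\vu_n)$ be weak solutions of the observed system with $\ep_n\to0$ and $\|\vf_n\|_\infty\le\Ov f$. Let $(\tvr_n,\tvu_n)$ be solutions of \eqref{i5} with the data $(\ep_n,\vf_n,\vu_n)$, and with fixed $\Lambda\ge0$ and $I_\delta$, that satisfy \eqref{s6}. Then, for all large $n$, the difference $\vw_n=\vu_n-\tvu_n$ obeys
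\begin{align}
\intO{p(\vr_n|\tvr_n)}&\aleq\ep_n^2\|\Grad\vw_n\|_2^2,\label{r1}\\
\frac\mu2\|\Grad\vw_n\|_2^2+\Lambda\|I_\delta[\vw_n]\|_2^2&\le2\|\Grad\tvu_n\|_\infty\|\vw_n\|_2^2.\label{r2}
\end{align}
\end{Proposition}

The proof occupies the next three subsections, in which we drop the index $n$. Relative energy and Bogovskii multipliers have been combined in a similar way to prove the stability of equilibria, see e.g. Feireisl, Lu and Sun \cite{FLS}.

\subsection{Relative energy inequality}

We derive the steady form of the inequality of Feireisl, Jin and Novotn\'y \cite{FJN}. Let $\vg=\Lambda I_\delta[\vw]$ denote the nudging force, which is bounded in $L^\infty$ uniformly in $n$. Let $H(\tvr)=\tvr^{\gamma-1}/(\gamma-1)$. By \eqref{a10}, $\vr\vu\in L^s$, so \eqref{m3} holds for $\psi\in W^{1,q}$.

We subtract \eqref{m4} with $\bfphi=\tvu$ from \eqref{m5}, and use \eqref{m3} with $\psi=\frac12|\tvu|^2$:
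\[
\DD(\vu,\vw)\le\intO{\vr\vw\cdot\big(\vf-\tvu\cdot\Grad\tvu-\vw\cdot\Grad\tvu\big)}-\frac1{\ep^2}\intO{p(\vr)\Div\tvu}.
\]
By \eqref{i5},
\[
\vf-\tvu\cdot\Grad\tvu=\frac1{\ep^2}\Grad H(\tvr)-\frac{\LL\tvu+\vg}{\tvr},\qquad\tvu\cdot\Grad H(\tvr)=-p'(\tvr)\Div\tvu.
\]
Moreover, $\intO{\vr\vu\cdot\Grad H(\tvr)}=0$ and $\intO{p(\tvr)\Div\tvu}=-\intO{\tvr\tvu\cdot\Grad H(\tvr)}=0$. Since $\tvr p'(\tvr)=\gamma p(\tvr)$, these identities give
\[
\intO{\big[\vr\vw\cdot\Grad H(\tvr)-p(\vr)\Div\tvu\big]}=-\intO{p(\vr|\tvr)\Div\tvu}.
\]
Finally, $\DD(\tvu,\vw)=-\intO{\LL\tvu\cdot\vw}$. We arrive at
\begin{align}
\DD(\vw,\vw)+\Lambda\|I_\delta[\vw]\|_2^2\le&-\intO{\vr\vw\cdot(\vw\cdot\Grad\tvu)}-\frac1{\ep^2}\intO{p(\vr|\tvr)\Div\tvu}\nonumber\\
&-\intO{\frac{\vr-\tvr}{\tvr}\,(\LL\tvu+\vg)\cdot\vw}.\label{r3}
\end{align}

\subsection{Density perturbation}

For large $n$ we have $\frac12\le\tvr\le\frac32$. Decompose
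\[
\vr-\tvr=z+y,\qquad z=\min\{\vr,2\}-\tvr,\qquad y=(\vr-2)_+,
\]
and put $X=\intO{p(\vr|\tvr)}$. Treating the cases $\vr\le2$ and $\vr>2$ separately, one checks that the three quantities
\[
p(\vr|\tvr),\qquad z^2+y^\gamma,\qquad\big(p(\vr)-p(\tvr)\big)z
\]
are pointwise comparable, and that $y^t\aleq p(\vr|\tvr)$ for $1\le t\le\gamma$. By \eqref{a10} and \eqref{s6}, $X\to0$ as $n\to\infty$, so we may assume $X\le1$. As $|z|\le2$ and $\langle z\rangle=-\langle y\rangle$, we get
\begin{equation}\label{r4}
\|z\|_2+\|p(\vr)-p(\tvr)\|_1\aleq X^{\frac12},\qquad\|z\|_{s'}\aleq X^{\frac1{s'}},\qquad\|y\|_s\aleq X^{\frac1s},\qquad|\langle z\rangle|\aleq X.
\end{equation}
Furthermore, \eqref{a9} and $\frac1s+\frac\tau\gamma\ge1$ imply
\begin{equation}\label{r5}
\big\|y|\vw|^2\big\|_s\aleq X^{\frac\tau\gamma}\|\Grad\vw\|_2^2,\qquad
\|y\vw\|_s\le\|y\|_s^{\frac12}\big\|y|\vw|^2\big\|_s^{\frac12}\aleq X^{\frac12}\|\Grad\vw\|_2.
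\end{equation}

Take $\bfphi=\mathcal B[z-\langle z\rangle]$. It satisfies $\|\bfphi\|_{1,2}\aleq X^{1/2}$ and $\|\bfphi\|_{1,s'}\aleq X^{1/s'}$, and it is an admissible test function in \eqref{m4} thanks to \eqref{a10}. The difference of the two momentum equations gives
\begin{align}
\frac1{\ep^2}\intO{\big(p(\vr)-p(\tvr)\big)(z-\langle z\rangle)}&=\DD(\vw,\bfphi)+\intO{\vg\cdot\bfphi}-\intO{\vr\vw\otimes\vw:\Grad\bfphi}\nonumber\\
&\quad-\intO{\vr(\vw\otimes\tvu+\tvu\otimes\vw):\Grad\bfphi}\nonumber\\
&\quad-\intO{(\vr-\tvr)\big(\tvu\otimes\tvu:\Grad\bfphi+\vf\cdot\bfphi\big)}.\label{r6}
\end{align}
By \eqref{r4}, the left--hand side is at least $\ep^{-2}(cX-CX^{3/2})$, with $c>0$. The five terms on the right are estimated as follows.
\begin{itemize}
\item The first two are bounded by $CX^{1/2}\|\Grad\vw\|_2$.
\item The third is bounded by $\|\vr|\vw|^2\|_s\|\Grad\bfphi\|_{s'}\aleq\|\Grad\vw\|_2^2$, in view of \eqref{a9}.
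\item Since $\vr\le2+y$, the fourth is bounded by $C(\|\vw\|_2\|\Grad\bfphi\|_2+\|y\vw\|_s\|\Grad\bfphi\|_{s'})\aleq X^{1/2}\|\Grad\vw\|_2$.
\item The fifth is bounded by $C(\|z\|_2\|\bfphi\|_{1,2}+\|y\|_s\|\bfphi\|_{1,s'})\aleq X$.
\end{itemize}
Thus $\ep^{-2}X\aleq X+\|\Grad\vw\|_2^2$ for large $n$. This proves \eqref{r1}.

\subsection{Velocity perturbation}

We turn to the right--hand side of \eqref{r3}. By \eqref{r5},
\[
\Big|\intO{\vr\vw\cdot(\vw\cdot\Grad\tvu)}\Big|\le2\|\Grad\tvu\|_\infty\|\vw\|_2^2+CX^{\frac\tau\gamma}\|\Grad\vw\|_2^2.
\]
The function $\Div\tvu=-\ep^2\Div(\pi\tvu)$ tends to zero in $L^q$ and is bounded in $W^{1,q}$. It therefore tends to zero uniformly, and \eqref{r1} gives
\[
\frac1{\ep^2}\Big|\intO{p(\vr|\tvr)\Div\tvu}\Big|\aleq\|\Div\tvu\|_\infty\|\Grad\vw\|_2^2=o(1)\|\Grad\vw\|_2^2.
\]
Finally, $\LL\tvu+\vg$ is bounded in $L^q$, where $q\ge s'>3$. By \eqref{r4}, \eqref{r5} and \eqref{r1},
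\[
\Big|\intO{\frac{\vr-\tvr}{\tvr}(\LL\tvu+\vg)\cdot\vw}\Big|\aleq\|z\|_2\|\vw\|_6+\|y\vw\|_s\aleq X^{\frac12}\|\Grad\vw\|_2\aleq\ep\|\Grad\vw\|_2^2.
\]
As $\DD(\vw,\vw)\ge\mu\|\Grad\vw\|_2^2$, we obtain \eqref{r2} for large $n$. Proposition \ref{P3} is proved. \qed

\subsection{Proof of Theorem \ref{T1}}

We may increase $q$ and assume $q\ge s'$. Consider any sequence of weak solutions $(\vr_n,\vu_n)$ with $\ep_n\to0$ and $\|\vf_n\|_\infty\le\Ov f$. Pass to a subsequence satisfying \eqref{a11}, and let $(\vv,\Pi)$ be the resulting solution of the target system. Choose $M$, $\Lambda$, $\delta$ as in \eqref{s1}, and let $(\tvr_n,\tvu_n)$ be the synchronized solutions from Proposition \ref{P2}.

For large $n$ we have $\|\Grad\tvu_n\|_\infty\le M$. Then \eqref{r2} and \eqref{s2} give
\[
\frac\mu2\|\Grad\vw_n\|_2^2+\Lambda\|I_\delta[\vw_n]\|_2^2\le2M\|\vw_n\|_2^2\le\frac\mu4\|\Grad\vw_n\|_2^2+\Lambda\|I_\delta[\vw_n]\|_2^2.
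\]
Hence $\vw_n=0$, and \eqref{r1} yields $\vr_n=\tvr_n$. In other words,
\[
(\vr_n,\vu_n)=(\tvr_n,\tvu_n)\quad\mbox{for all large }n.
\]
Along the subsequence, the weak solutions therefore satisfy \eqref{s6} and \eqref{m10}.

If no constants $\ep_0$, $C$ as in the theorem existed, there would be weak solutions with $\ep_n<1/n$ that violate \eqref{m9} with $C=n$. This contradicts what we have just shown. \qed

\subsection{Proof of Theorem \ref{T2}}

Here $\Lambda=0$ is admissible for each solution $\vv$ of \eqref{i4}. If $\vv'$ is another solution, \eqref{s3} gives $\|\Grad(\vv'-\vv)\|_2\aleq\|\Grad(\vv'-\vv)\|_2^2$. Thus the solutions are isolated. They form a compact subset of $W^{1,2}_0$, so there are finitely many of them, say $\vv^1,\dots,\vv^k$.

Let $\ep_n\to0$ be arbitrary. For $\Lambda=0$, system \eqref{i5} coincides with the observed system, and its strong solutions are weak solutions in the sense of Definition \ref{D1}. Proposition \ref{P2} provides, for each $j$, solutions whose velocities converge to $\vv^j$. Hence there are at least $k$ weak solutions for large $n$.

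Suppose that there are more than $k$ for infinitely many $n$. By Theorem \ref{T1}, after passing to a subsequence, we find two distinct solutions $(\vr_n,\vu_n)$ and $(\tvr_n,\tvu_n)$ that satisfy \eqref{m9} with some $q\ge s'$, and whose velocities converge in $C^1$ to the same $\vv=\vv^j$. Proposition \ref{P3} with $\Lambda=0$ gives
\[
\|\Grad\vw_n\|_2\aleq\|\vw_n\|_2,\qquad\|\vr_n-\tvr_n\|_2\aleq\ep_n\|\vw_n\|_2.
\]
In particular, $\vw_n\ne0$. Along a further subsequence, $\vw_n/\|\vw_n\|_2\to\vz$ weakly in $W^{1,2}_0$ and strongly in $L^2$, so that $\|\vz\|_2=1$. Also, $(\vr_n-\tvr_n)/\|\vw_n\|_2\to0$ in $L^2$. We have
\begin{align*}
\vr_n\vu_n-\tvr_n\tvu_n&=\vr_n\vw_n+(\vr_n-\tvr_n)\tvu_n,\\
\vr_n\vu_n\otimes\vu_n-\tvr_n\tvu_n\otimes\tvu_n&=\vr_n(\vw_n\otimes\vu_n+\tvu_n\otimes\vw_n)+(\vr_n-\tvr_n)\tvu_n\otimes\tvu_n.
\end{align*}
We subtract the weak formulations for the two solutions, with solenoidal $\bfphi$ in \eqref{m4}, divide by $\|\vw_n\|_2$, and let $n\to\infty$. It follows that $\Div\vz=0$ and that $\vz$ solves the target system linearized at $\vv$. This contradicts non--degeneracy. \qed

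\end{document}
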